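\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SO}{SO}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Lie}{\mathcal{L}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title{Minimality and irreducibility for the heavy top}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a rigid body turning about a fixed point under gravity. In the cases of Euler, Lagrange and Kovalevskaya its motion is given by abelian functions. We show that in every other case the equations of motion are irreducible in the sense of Painlev\'e: their general solution cannot be obtained from algebraic functions, abelian functions, linear differential equations of any order and non-linear equations of order at most two. More precisely, the generic type of a generic level set of the classical integrals is minimal and geometrically trivial.

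In the first part of the paper we prove that an algebraic volume preserving flow on a compact real threefold has a minimal and trivial generic type unless it preserves a non-zero closed algebraic $1$-form. In the second part we show that only the three classical tops have such a form.
\end{abstract}

\maketitle

\section{Introduction}

Let $I=\operatorname{diag}(I_1,I_2,I_3)$, with all $I_j>0$, be the inertia tensor of a rigid body with a fixed point, and let $r\in\RR^3$ be the position of its centre of mass multiplied by its weight. We call the pair $(I,r)$ a \emph{top}. Its motion is governed by the Euler--Poisson equations
\begin{equation}\label{EP}
M'=M\times\omega+\gamma\times r,\qquad \gamma'=\gamma\times\omega,\qquad \omega=I^{-1}M,
\end{equation}
where $M$ is the angular momentum and $\gamma$ is the vertical unit vector, both seen from the body. The equations restrict to each of the complex varieties
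\[
X_{h,c}:=\left\{(M,\gamma)\in\CC^6:\ \gamma\cdot\gamma=1,\ M\cdot\gamma=c,\ \tfrac12M\cdot\omega+r\cdot\gamma=h\right\}.
\]

The classical problem about \eqref{EP} is to find all tops for which the equations can be solved in known functions. Three families were found by Euler, Lagrange and Kovalevskaya \cite{Kov}; we call these tops \emph{classical}. They have since been characterised in several ways. By work of Kovalevskaya and Lyapunov they are the only tops whose solutions are all single-valued. By work of Poincar\'e and Husson \cite{Husson} they are the only ones with a fourth algebraic first integral, and Ziglin \cite{Ziglin} extended this to meromorphic integrals. Maciejewski and Przybylska \cite{MacPrz} later treated non-integrability by differential Galois theory. An account of the subject is given in \cite{Kozlov}.

These theorems do not exclude a solution in known functions. A system with branching solutions and no further first integral may still be solved by a chain of linear equations, or by Painlev\'e transcendents. Excluding this is Painlev\'e's problem of \emph{irreducibility}, made precise by Nishioka \cite{Nishioka} and Umemura \cite{Umemura}. Its model theoretic counterpart is \emph{minimality} (see \cite{NagPil} and Appendix \ref{app}), which says that over any differential field a generic solution either remains generic or becomes algebraic.

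Our main result settles the irreducibility problem for all tops. Let $k_0$ be the field generated by the entries of $I$ and $r$. We say that $(h,c)$ is \emph{generic} if $h$ and $c$ are algebraically independent over $k_0$.

\begin{theorem}\label{thm:top}
Let $(h,c)$ be generic. The generic type of \eqref{EP} on $X_{h,c}$ is minimal if and only if the top is not classical. In that case it is also geometrically trivial.
\end{theorem}

This can be stated without model theory. Call a germ $a=(M(t),\gamma(t))$ of a solution \emph{general} if its trajectory is Zariski dense in $X_{h,c}$ for some generic $(h,c)$. Call a tower of differential fields $\CC=L_0\subseteq\ldots\subseteq L_n$ \emph{admissible} if each step is strongly normal or has transcendence degree at most $2$. Strongly normal steps account for linear equations of any order and for abelian functions.

\begin{corollary}\label{cor:top}
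Assume that the top is not classical.
\begin{enumerate}
\item Almost every initial condition in $\RR^3\times S^2$ gives a general solution.
\item A general solution has transcendence degree $3$ over every field in an admissible tower of fields of meromorphic germs.
\item If $a_1,\ldots,a_n$ are general solutions, none of which is algebraic over another, then $\td_{\CC}\CC(a_1,\ldots,a_n)=3n$.
\end{enumerate}
\end{corollary}

We deduce Theorem \ref{thm:top} from a general criterion. It applies, for example, to an irreducible regular energy level with compact real locus of any real algebraic Hamiltonian system with two degrees of freedom. By an \emph{algebraic form} we mean a differential form whose coefficients are algebraic, possibly multivalued, functions.

\begin{theorem}\label{thm:criterion}
Let $X$ be a smooth, geometrically irreducible real variety of dimension $3$ with $X(\RR)$ compact and non-empty. Let $v$ be a regular vector field on $X$ preserving a non-zero regular $3$-form, both defined over $\RR$. If $v$ preserves no non-zero closed algebraic $1$-form, then the generic type of $(X,v)$ is minimal and geometrically trivial.
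\end{theorem}

The closest earlier result known to us is due to Jaoui \cite{Jaoui}, who proved geometric triviality for algebraic presentations of compact mixing Anosov flows of dimension $3$. The idea of using the real dynamics to exclude algebraic factors comes from his work. Theorem \ref{thm:criterion} needs no hyperbolicity or ergodicity, so it applies to systems close to integrable ones, such as a fast top. The form in its hypothesis is ruled out by Ziglin's theorem when two moments of inertia are equal. Otherwise it is ruled out by a residue computation, which adapts the method of Lyapunov and Kozlov of detecting non-integrability through branching in complex time (see \cite{Kozlov}).

Section \ref{background} collects the facts about the top that we need. In Section \ref{criterion} we prove Theorem \ref{thm:criterion}, and in Section \ref{application} we apply it to \eqref{EP}. Appendix \ref{app} recalls the results on minimal types used in the proofs.

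\subsection*{Notation and conventions}

\begin{itemize}
\item For a field $L$ we write $L^{\alg}$ for its algebraic closure, and $\td$ stands for transcendence degree. The differential field generated by $a$ over $L$ is $L\langle a\rangle$.
\item A vector field $v$ on an irreducible variety $X$ is regarded as a derivation of $\CC(X)$, and is extended in the unique way to $\CC(X)^{\alg}$. The Lie derivative is denoted by $\Lie_v$.
\item A Zariski closed set is \emph{invariant} if it is preserved by the local flow of $v$. Its irreducible components are then invariant too.
\item The scalar product on $\CC^3$ is bilinear.
\end{itemize}

\section{Background on the heavy top}\label{background}

Up to a permutation of the axes, the classical tops are the following.
\begin{itemize}
\item Euler: $r=0$.
\item Lagrange: $I_1=I_2$ and $r_1=r_2=0$, or $I_1=I_2=I_3$.
\item Kovalevskaya: $I_1=I_2=2I_3$ and $r_3=0$.
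\end{itemize}
Each of them has a polynomial first integral which is non-constant on $X_{h,c}$ for generic $(h,c)$. We use the following special case of the converse.

\begin{theorem}[\cite{Husson,Ziglin}]\label{thm:Ziglin}
If a top is not classical, then on the variety $\gamma\cdot\gamma=1$ every polynomial first integral of \eqref{EP} is algebraically dependent on $M\cdot\gamma$ and $\frac12M\cdot\omega+r\cdot\gamma$.
\end{theorem}

Any two generic pairs $(h,c)$ are conjugate under $\Aut(\CC/k_0)$, so it suffices to prove Theorem \ref{thm:top} for one of them. We fix a real generic pair with
\begin{equation}\label{hc}
h>|r|+\frac{c^2}{2\min_jI_j},
\end{equation}
and write $X:=X_{h,c}$ whenever a top is under discussion. Then $X(\RR)$ is compact and non-empty. By generic smoothness the three equations of $X$ have independent differentials along $X$, so $X$ is smooth of pure dimension $3$. The vector field $v$ given by \eqref{EP} has divergence zero on $\CC^6$. Dividing the standard volume form by those three differentials, we get a real invariant volume form on $X$.

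\begin{lemma}\label{lem:simply}
If $I$ is not a scalar matrix, then $X(\CC)$ is irreducible and simply connected.
\end{lemma}

\begin{proof}
Project $X$ to the quadric $Q=\{\gamma\cdot\gamma=1\}$, which is homotopy equivalent to $S^2$. If $\gamma\cdot I\gamma\neq0$, write $M=cI\gamma/(\gamma\cdot I\gamma)+m$. The fibre over $\gamma$ is then given by
\[
m\cdot\gamma=0,\qquad \tfrac12m\cdot I^{-1}m=h-V(\gamma),\qquad\text{where } V(\gamma):=r\cdot\gamma+\frac{c^2}{2\,\gamma\cdot I\gamma}.
\]
The quadratic form is non-degenerate on $\gamma^\perp$. So the fibre is isomorphic to $\CC^\times$ if $V(\gamma)\neq h$, and is a pair of crossing lines if $V(\gamma)=h$. If $\gamma\cdot I\gamma=0$, then replacing $M$ by $M+sI\gamma$ preserves the plane $M\cdot\gamma=c$ and adds $sc$ to the energy. In this case the fibre is a smooth curve isomorphic to $\CC$.

Thus all fibres are reduced curves and the general one is irreducible. Hence $X$ is irreducible. Moreover, by \cite[Lemma 1.5]{Nori}, for a morphism of smooth varieties with connected general fibre $Z$ and a smooth point in each fibre, the sequence $\pi_1(Z)\to\pi_1(X)\to\pi_1(Q)$ is exact. The function $V$ is non-constant, since its even part is. It takes the value $h$ because $h$ is transcendental over $k_0(c)$. For a general fibre $Z$ close to a pair of lines, a generator of $\pi_1(Z)$ lies in a small ball in $X$ around the crossing point. Therefore $\pi_1(X)$ is trivial.
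\end{proof}

\section{Invariant closed forms and minimality}\label{criterion}

\subsection{Setup and first results}

In this section $X$ is any smooth irreducible variety with a regular vector field $v$, and $K:=\CC(X)$.

\begin{definition}
An \emph{invariant closed form} on $X$ is an element $\theta$ of $\Omega^1_{K^{\alg}/\CC}$ with $d\theta=0$ and $\Lie_v\theta=0$.
\end{definition}

For a closed form, $\Lie_v\theta=d(\theta(v))$. So invariance means that $\theta(v)$ is a constant, and then $\int\theta-\theta(v)t$ is constant along solutions.

\begin{lemma}\label{lem:etale}
Let $\theta$ be an invariant closed form. There is a proper invariant Zariski closed set $\Sigma\subseteq X$ such that $\theta$ is regular on a connected finite \'etale cover of $X\setminus\Sigma$.
\end{lemma}

\begin{proof}
Let $\Gamma\subseteq T^*X$ be the Zariski closure of the graph of $\theta$. Let $X\setminus\Sigma$ be the largest open set over which the normalisation of $\Gamma$ is finite and \'etale. A point lies outside $\Sigma$ exactly when, over some analytic neighbourhood of it, $\Gamma$ is a finite union of graphs of holomorphic forms. The local flow of $v$ acts on $T^*X$ and preserves $\Gamma$, because $\Lie_v\theta=0$. Hence it preserves $\Sigma$.
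\end{proof}

\begin{proposition}\label{prop:nosurface}
Assume that $X$ is affine and simply connected, that $X$ and $v$ are defined over $\RR$, and that $X(\RR)$ is compact and non-empty. If $X$ has no invariant hypersurface, then every invariant closed form is zero.
\end{proposition}

\begin{proof}
The set $\Sigma$ of Lemma \ref{lem:etale} has codimension at least $2$, so its complement is simply connected. Thus $\theta$ is regular on $X\setminus\Sigma$, and hence on $X$. As $X$ is affine and $H^1(X,\CC)=0$, the algebraic de Rham theorem gives a regular function $g$ with $\theta=dg$. The constant $v(g)$ is zero, since $g$ is bounded along real trajectories. So the level sets of $g$ are invariant, and $g$ must be constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}

Let $\Omega$ be the invariant $3$-form, and assume that there is no non-zero invariant closed form.

First, the generic type $p$ of $(X,v)$ is orthogonal to the constants. Otherwise, by Theorem \ref{thm:facts}(2), $K$ contains either a non-constant first integral $g$, or the function field of a non-trivial commutative algebraic group on which $v$ is translation invariant. Then $dg$, or a translation invariant $1$-form on the group, is a non-zero invariant closed form.

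By Theorem \ref{thm:facts}(1) there is a tuple $b$ in $K^{\alg}$ whose type over $\CC$ is minimal and trivial. Put $F:=\CC\langle b\rangle^{\alg}$. If $\td_\CC F=3$, then $p$ is interalgebraic with $\tp(b/\CC)$ and we are done. If $\td_\CC F=1$, then $dy/v(y)$ is an invariant closed form for any $y\in F\setminus\CC$. So assume that $\td_\CC F=2$. We will construct an invariant closed form in this case too.

\begin{lemma}\label{lem:real}
The field $F$ is the algebraic closure of $F_0:=F\cap\RR(X)$.
\end{lemma}

\begin{proof}
Let $\sigma\in\Aut(K^{\alg}/\RR(X))$. It commutes with $v$ and preserves $\CC$ setwise, so $\tp(\sigma b/\CC)$ is minimal. The fields $F$ and $\sigma F$ are not algebraically independent over $\CC$, since $2+2>3$. By minimality $\sigma b$ lies in $F$. Thus $F$ is stable under all such $\sigma$, and the minimal polynomial over $\RR(X)$ of any element of $F$ has its coefficients in $F_0$.
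\end{proof}

Choose algebraically independent $y_1,y_2\in F_0$ and put $\mu:=dy_1\wedge dy_2$. Since $F_0$ is stable under $v$, we have $\Lie_v\mu=\delta\mu$ for some $\delta\in F_0$.

\begin{lemma}\label{lem:density}
There is a non-zero $g\in F$ with $v(g)=-\delta g$.
\end{lemma}

This lemma finishes the proof. Indeed, $g\mu$ is invariant, and it is closed because $\td_\CC F=2$. By Cartan's formula its contraction $\theta$ with $v$ is closed, and $\theta(v)=0$. Finally $\theta\neq0$, as $v$ does not vanish on $F$.

\begin{proof}[Proof of Lemma \ref{lem:density}]
Write $\Omega=\eta\wedge\mu$. This determines a non-zero relative form $\eta\in\Omega^1_{\RR(X)/F_0}$, and the invariance of $\Omega$ gives
\begin{equation}\label{eta}
\Lie_v\eta=-\delta\eta.
\end{equation}
We regard $\eta$ as a rational differential on the smooth projective curve $Z$ over $F$ with function field $KF$. There are three cases.

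\medskip
\emph{Case 1: $\eta$ has a non-zero residue.} Let $z$ be a local parameter at a point where the residue $g$ is non-zero. On $F((z))$ we have $v=v_F+v(z)\,\partial/\partial z$, where $v_F$ acts on the coefficients. Hence
\[
\Lie_v(f\,dz)=v_F(f)\,dz+d(f\,v(z)),
\]
and so $\Res\Lie_v\eta=v(\Res\eta)$. By \eqref{eta}, $v(g)=-\delta g$.

\medskip
\emph{Case 2: $\eta$ has no residues and is not exact.} Then $\eta$ defines a non-zero class $\eta_0\in H^1_{\mathrm{dR}}(Z/F)$. If $\nabla$ is the Gauss--Manin connection, \eqref{eta} says that $\nabla_v\eta_0=-\delta\eta_0$. Choose a derivation $\partial$ of $F$ over $\CC$ with $\mu(v,\partial)=1$. Applying $v$ to this equality gives $\mu(v,[v,\partial])=-\delta$, that is,
\[
[v,\partial]=-\delta\,\partial+e\,v\qquad\text{for some } e\in F.
\]
Put $\eta_j:=\nabla_\partial^j\eta_0$. As $\nabla$ is flat,
\[
\nabla_v\eta_{j+1}=\nabla_\partial\nabla_v\eta_j-\delta\eta_{j+1}+e\nabla_v\eta_j.
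\]
By induction on $j$ we obtain
\begin{equation}\label{flag}
\nabla_v\eta_j\equiv-(j+1)\delta\,\eta_j \pmod{F\eta_0+\ldots+F\eta_{j-1}}.
\end{equation}

Let $W$ be the span of all the $\eta_j$ and let $m:=\dim W\geq1$. Then $W$ has basis $\eta_0,\ldots,\eta_{m-1}$. It is stable under $\nabla_v$ and $\nabla_\partial$, and hence under $\nabla$. Spread $Z$ out to a smooth projective family of curves over a smooth complex surface. Then $W$ corresponds to a local subsystem of the first cohomology of the fibres. By a theorem of Deligne \cite[Corollaire 4.2.8]{Deligne} the determinant of such a subsystem has finite monodromy. The Gauss--Manin connection has regular singularities \cite{DeligneReg}, so $\bigwedge^mW$ has a horizontal generator $\xi$ defined over the algebraically closed field $F$.

Write $\eta_0\wedge\ldots\wedge\eta_{m-1}=f\xi$ with $f\in F^\times$. By \eqref{flag} we have $v(f)=-N\delta f$, where $N=m(m+1)/2$. So we can take for $g$ an $N$-th root of $f$.

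\medskip
\emph{Case 3: $\eta$ is exact.} Here we use the real points. Taking a trace, we get $\eta=dw$ with $w\in\RR(X)$, so $\Omega=dw\wedge\mu$. Let $Y$ be a smooth real affine surface with function field $F_0$ on which $v$ is regular and $\mu$ is regular and nowhere zero. Let $X^\circ\subseteq X$ be a non-empty real Zariski open set on which $w$ and the rational map $\pi:X\dashrightarrow Y$ are regular and $\Omega$ does not vanish. The measure $|\Omega|$ on $X(\RR)$ has finite positive mass. Let $\nu$ be its image on $Y(\RR)$.

Denote by $\varphi_t$ the flow of $v$ on $X(\RR)$, which is complete, and by $\psi_t$ its local flow on $Y(\RR)$. For $x\in X^\circ(\RR)$ the coordinates of $\pi(\varphi_tx)$ are meromorphic in $t$, and they agree with those of $\psi_t(\pi x)$ for small $t$. So the two points agree whenever both are defined. It follows that $\varphi_t(\pi^{-1}B)=\pi^{-1}(\psi_tB)$ up to a null set, for every Borel set $B$ in the domain of $\psi_t$. Thus $\nu$ is invariant under $\psi_t$.

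The change of variables formula for the map $(\pi,w)$ shows that $\nu=\rho\,|\mu|$, where
\[
\rho(y)=\int_\RR\#\{x\in X^\circ(\RR):\pi(x)=y,\ w(x)=s\}\,ds.
\]
The integrand is a semialgebraic function of $(y,s)$ with finitely many values. So $\rho(y)$ is a finite sum of lengths of intervals, and $\rho$ is a semialgebraic function with values in $[0,\infty]$. Since $\nu$ has finite positive mass, there is a disc in $Y(\RR)$ on which $\rho$ is finite, positive and analytic. On that disc the invariance of $\nu$ reads $v(\rho)=-\delta\rho$. Being analytic and semialgebraic there, $\rho$ is algebraic over $F_0$. An embedding of $F_0(\rho)$ into $F$ over $F_0$ commutes with $v$, and we take for $g$ the image of $\rho$.
\end{proof}

\section{Application to the heavy top}\label{application}

We return to the notation of Section \ref{background}. Our aim is to show that for a non-classical top there is no non-zero invariant closed form on $X$. Let $v_0$ be the vector field \eqref{EP} of the \emph{free} top $(I,0)$, and let $X_0$ be its level set for the same pair $(h,c)$. The function $G:=M\cdot M$ is a first integral of $v_0$.

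Along a trajectory of $v_0$, both $M$ and $\gamma$ solve the linear equation
\begin{equation}\label{Poisson}
\xi'=\xi\times\omega(t).
\end{equation}
The scalar product of two solutions of \eqref{Poisson} is constant, and their vector product is again a solution. Hence $v_0$ commutes with the vector field
\[
u:\qquad M'=0,\quad \gamma'=\gamma\times M,
\]
which rotates $\gamma$ about $M$ with angular speed $\sqrt G$.

\subsection{Symmetric tops}

\begin{proposition}\label{prop:symmetric}
If a non-classical top has two equal moments of inertia, then $X$ has no invariant surface. Consequently, every invariant closed form on $X$ is zero.
\end{proposition}

\begin{proof}
We may assume that $I_1=I_2\neq I_3$. Suppose that $X$ contains an invariant surface. Then it contains an irreducible one, $D$, defined over $k_0(h,c)^{\alg}$. The Zariski closure of $D$ over $k_0$ is an invariant hypersurface in the variety $\gamma\cdot\gamma=1$. The scaling $(M,\gamma)\mapsto(sM,s^2\gamma)$ multiplies $v$ by a constant. So the cone over this hypersurface is an invariant hypersurface in $\CC^6$. It is defined by a squarefree weighted homogeneous polynomial $P\in k_0[M,\gamma]$, which vanishes on $D$ but not on all of $\gamma\cdot\gamma=1$. As $v$ raises weights by one,
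\[
v(P)=\kappa P
\]
for a real linear form $\kappa=\kappa_1M_1+\kappa_2M_2+\kappa_3M_3$.

We claim that $\kappa=0$. Let $P_0$ be the part of $P$ of lowest degree in $\gamma$. Since $v_0$ preserves the degree in $\gamma$ and $v-v_0$ raises it, we have $v_0(P_0)=\kappa P_0$. Now $\omega=M/I_1+\lambda e_3$, where $e_3$ is the third basis vector and $\lambda=(I_3^{-1}-I_1^{-1})M_3$ is a first integral of $v_0$. So the real flow of $v_0$ is the composition of two commuting uniform rotations: one of $\gamma$ about $M$, and one of both vectors about $e_3$.

Choose a real initial point with $P_0\neq0$, $M_3\neq0$ and $(M_1,M_2)\neq0$. Along its trajectory $P_0$ is a non-zero trigonometric polynomial $q(t)$, and
\[
q'(t)=\left(\kappa_3M_3+\alpha e^{i\lambda t}+\bar\alpha e^{-i\lambda t}\right)q(t),
\]
where $\alpha=0$ only if $\kappa_1=\kappa_2=0$. Comparing the highest frequencies gives $\alpha=0$. Then $\kappa_3=0$, because $q$ is bounded on $\RR$ and $\kappa_3M_3$ is real. This proves the claim.

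So $P$ is a first integral, and by Theorem \ref{thm:Ziglin} it is constant on $X$. It vanishes on $D$, hence on $X$. But the Zariski closure of $X$ over $k_0$ is the whole variety $\gamma\cdot\gamma=1$, which is a contradiction. The last assertion follows from Lemma \ref{lem:simply} and Proposition \ref{prop:nosurface}.
\end{proof}

\subsection{The free top}

If the three moments are distinct, then $X$ may contain an invariant surface, as it does in the Hess--Appelrot case. So we argue differently, by degenerating to the free top. Assume from now on that $I_1<I_2<I_3$.

We recall the real motion of the free top (see \cite[\S 37]{LL}). For $2hI_2<G<2hI_3$ the vector $M(t)$ is periodic with some period $T(G)$. By \eqref{hc} we have $c^2<G$, so the components of the level set of $G$ in $X_0(\RR)$ are tori, on which $v_0$ and $u$ are linear flows. After one period, $\gamma$ has been rotated about $M$ through the angle
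\[
\Psi(G)=\sqrt G\int_0^{T(G)}\frac{M_1^2/I_1+M_2^2/I_2}{M_1^2+M_2^2}\,dt\ \geq\ \frac{\sqrt G}{I_2}\,T(G).
\]
The functions $T$ and $\Psi$ are analytic. As $G$ approaches the value $2hI_2$ of the separatrix, $T$ tends to infinity, and hence so does $\Psi$. In particular, neither is constant on any interval.

\begin{lemma}\label{lem:free}
Every invariant closed form for $(X_0,v_0)$ is equal to $\phi\,dG$, where $\phi$ is an algebraic function of $G$.
\end{lemma}

\begin{proof}
Let $\theta$ be such a form, put $a:=\theta(v_0)\in\CC$, and let $\Sigma$ be as in Lemma \ref{lem:etale}. The tori with $\Psi/2\pi$ irrational are dense in the above family. Every orbit in such a torus is dense in it, so the torus is either contained in $\Sigma$ or disjoint from it. The family is Zariski dense in $X_0$, so one of these tori is disjoint from $\Sigma$, and then so are all nearby tori. We work on a connected finite cover of their union on which $\theta$ is single-valued. Choose $n\geq1$ such that the $n$-th power of every loop lifts to a loop.

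The function $\theta(u)$ is a first integral of $v_0$, because $[u,v_0]=0$. So it is constant on each torus of the cover with dense orbits, and by continuity on every torus. We integrate $\theta$ over two continuous families of loops; as $\theta$ is closed, the integrals do not depend on $G$. The first loop follows $u$ for time $2\pi n/\sqrt G$. It shows that
\[
\theta(u)=\beta\sqrt G\qquad\text{for some }\beta\in\CC.
\]
The second follows $v_0$ for time $nT$ and returns along $u$ through the angle $n\Psi$. It shows that
\begin{equation}\label{periods}
aT(G)-\beta\Psi(G)\ \text{ is constant}.
\end{equation}
In particular, if one of $\theta(v_0)$ and $\theta(u)$ vanishes, then so does the other. This holds for every invariant closed form.

The general fibre of $G$ on $X_0$ is irreducible, being a bundle of smooth conics over a smooth intersection of two quadrics. So $G$ is not a square in $\CC(X_0)$. Hence $\theta$ has a Galois conjugate $\theta'$ with $\theta'(v_0)=a$ and $\theta'(u)=-\theta(u)$. Applying the previous paragraph to $\theta+\theta'$ and $\theta-\theta'$, we get $\theta(v_0)=\theta(u)=0$. The fields $v_0$ and $u$ span the kernel of $dG$ at a general point, so $\theta=\phi\,dG$. Finally $d\phi\wedge dG=0$, since $\theta$ is closed.
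\end{proof}

We also need the behaviour of the free top in complex time.

\begin{lemma}\label{lem:residue}
Let $M(t)$ be a solution of $M'=M\times\omega$ with $M\cdot\omega=2h$ and $G\notin\{0,2hI_1,2hI_2,2hI_3\}$. Then $M$ and all solutions of \eqref{Poisson} are meromorphic on $\CC$. If $r\neq0$, then $M$ has a pole $t_1$ such that the linear functional
\[
\xi\longmapsto\Res_{t=t_1}\ r\cdot(M\times\xi)\,dt
\]
does not vanish on the space $M^\perp$ of solutions of \eqref{Poisson} orthogonal to $M$.
\end{lemma}

\begin{proof}
The equations $M\cdot I^{-1}M=2h$ and $M\cdot M=G$ define a smooth curve of genus one in $\mathbb{P}^3$, on which $M\times\omega$ is a holomorphic vector field without zeros. So $M(t)$ is an elliptic function. It has simple poles corresponding to the four points at infinity, which are given by
\[
M_1^2:M_2^2:M_3^2=(I_2^{-1}-I_3^{-1}):(I_3^{-1}-I_1^{-1}):(I_1^{-1}-I_2^{-1}).
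\]
These four directions span $\CC^3$.

Let $m$ be the residue of $M$ at a pole. Then $m\times I^{-1}m=-m$. So \eqref{Poisson} has a Fuchsian singularity there, whose residue matrix is skew-symmetric and has the eigenvalue $-1$. Its eigenvalues are therefore $-1,0,1$. The local monodromy is a unipotent element of $\SO_3(\CC)$ fixing the solution $M$. The stabiliser of a non-isotropic vector is a torus, so the monodromy is trivial. Thus all solutions are meromorphic.

Choose $t_1$ so that $r\cdot m\neq0$. The order of a non-zero solution at $t_1$ is an eigenvalue of the residue matrix, and its leading coefficient is a corresponding eigenvector. As the space of solutions has dimension $3$, all three orders occur. So the residue of a solution $\xi$ is $\ell(\xi)m$ for a non-zero linear functional $\ell$, and there is a solution $\zeta\neq0$ vanishing at $t_1$. Evaluating at $t_1$, we see that $\zeta$ is orthogonal to every solution in $\ker\ell$, including itself. Hence $\ker\ell=\zeta^\perp$ with $\zeta$ isotropic, and therefore $\ker\ell\neq M^\perp$.

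The functional in the statement is $(r\cdot m)\,\ell(M\times\xi)$. It remains to note that $\xi\mapsto M\times\xi$ maps $M^\perp$ onto itself, because $G\neq0$.
\end{proof}

\subsection{Asymmetric tops}

\begin{proposition}\label{prop:asymmetric}
If the moments of inertia are distinct and $r\neq0$, then every invariant closed form on $X$ is zero.
\end{proposition}

\begin{proof}
Let $v_\varepsilon$ be the vector field of the top $(I,\varepsilon r)$ and let $X_\varepsilon$ be its level set for the pair $(h,c)$. The varieties $X_\varepsilon$ form a smooth family $\mathcal{X}$ over a Zariski neighbourhood of $\varepsilon=0$. Dividing $M$ by $\sqrt\varepsilon$ identifies $(X_\varepsilon,v_\varepsilon)$ with $(X_{h/\varepsilon,\,c/\sqrt\varepsilon},\sqrt\varepsilon\,v)$. There is a field isomorphism $\CC\to\CC(\varepsilon)^{\alg}$ over $k_0$ sending $(h,c)$ to $(h/\varepsilon,c/\sqrt\varepsilon)$.

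Suppose that $X$ has a non-zero invariant closed form. By the above we get a non-zero relative rational form $\theta$ on a normal finite cover $\mathcal{X}'$ of $\mathcal{X}$, which is closed and $v_\varepsilon$-invariant along the fibres. By Abhyankar's lemma, after a base change $\varepsilon=s^N$ we may assume that $\mathcal{X}'$ is \'etale over the base change of $\mathcal{X}$ at the generic point of a component $X_0'$ of the fibre $s=0$. Multiplying $\theta$ by a power of $s$, we may assume that it is regular at that point and has a non-zero restriction $\theta_0$ to $X_0'$. Then $\theta_0$ is an invariant closed form for the free top. By Lemma \ref{lem:free}, $\theta_0=\phi\,dG$ with $\phi\neq0$ an algebraic function of $G$.

Let $U\subseteq X_0$ be a non-empty Zariski open set on which $G$ omits the values $0$, $c^2$, $2hI_1$, $2hI_2$, $2hI_3$. Shrinking $U$, we may assume that at all points of $X_0'$ above $U$ the cover is \'etale, $\theta$ is regular, and $\phi$ is regular and non-zero. Take the solution of $v_0$ with initial value $x_0\in U$ at $t=0$, and let $t_1$ be as in Lemma \ref{lem:residue}. Choose a loop $\Lambda$ in the $t$-plane, based at $0$, which winds once around $t_1$, winds around no other pole, and along which the solution stays in $U$. Fix $x_0'\in X_0'$ above $x_0$. The solution is single-valued, so for some $n\geq1$ its lift along $\Lambda^n$ is a loop at $x_0'$.

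Following $v_\varepsilon$ along $\Lambda^n$ defines a holomorphic map $R$ near $x_0'$ in $\mathcal{X}'$, which preserves $s$. It is the lift of the corresponding map on $\mathcal{X}$, and that map is the identity on $X_0$ by Lemma \ref{lem:residue}. So in local coordinates coming from $\mathcal{X}$ we have
\[
R(x)=x+\varepsilon S(x)+O(\varepsilon^2)
\]
for a local vector field $S$ on $X_0$.

Let $f$ be a holomorphic primitive of $\theta$ along the fibres near $x_0'$. Close up the trajectory from $x$ to $R(x)$ by a short path in its fibre. The integral of $\theta$ over the trajectory is $\theta(v_\varepsilon)\oint dt=0$. Hence $f(x)-f(R(x))$ is the integral of $\theta$ over the resulting loop. For fixed small $s$ these loops are homotopic, so this quantity depends only on $s$. Dividing by $\varepsilon$ and letting $s\to0$, we find that
\begin{equation}\label{constant}
\theta_0(S)=\phi\,dG(S)\ \text{ is constant near } x_0' \text{ in } X_0'.
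\end{equation}

On the other hand $v_\varepsilon(G)=2\varepsilon\,r\cdot(M\times\gamma)$, and therefore
\[
dG(S)=4\pi in\,\Res_{t=t_1}\ r\cdot(M\times\gamma)\,dt,
\]
computed along the solution of $v_0$. Now keep $M(0)$ fixed, and move $\gamma(0)$ along an arc of the conic $\gamma\cdot\gamma=1$ in the plane $M(0)\cdot\gamma=c$. This conic is smooth, since $G\neq0,c^2$. The factor $\phi$ is a non-zero constant along the arc. By \eqref{constant} the residue, which is linear in $\gamma(0)$, is constant on the arc, and hence on the plane. So it vanishes on $M^\perp$. This contradicts Lemma \ref{lem:residue}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:top}]
If the top is not classical, then $I$ is not scalar and $r\neq0$. By Section \ref{background} and Propositions \ref{prop:symmetric} and \ref{prop:asymmetric}, all hypotheses of Theorem \ref{thm:criterion} hold for $X$. So the generic type is minimal and trivial. If the top is classical, then a generic solution has transcendence degree $2$ over the value of the fourth integral, so its type is not minimal.
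\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
(1) Almost every point of $\RR^3\times S^2$ has transcendence degree $5$ over $k_0$. For such a point the pair $(h,c)$ is generic, and the point is generic in $X_{h,c}$ over $k_0(h,c)$. By minimality $X_{h,c}$ has no non-constant rational first integral. Hence the trajectory of every point outside a countable union of proper subvarieties is Zariski dense \cite{Bonnet}. This property is preserved by $\Aut(\CC/k_0(h,c))$, so it holds for all generic points.

(2) A general solution $a$ realises the generic type over $\CC$. Suppose that its transcendence degree is $3$ over $L_i$ and less than $3$ over $L_{i+1}$. By minimality $a$ is algebraic over $L_{i+1}$, so $\td(L_{i+1}/L_i)\geq3$. The step is then strongly normal, and so is generated by a tuple whose type is internal to the constants. This makes $\tp(a/L_i)$ non-orthogonal to the constants, which is impossible for a trivial minimal type.

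(3) By minimality the $a_i$ are pairwise independent over $\CC$. By triviality they are independent.
\end{proof}

\subsection{Some remarks}

Some hypothesis on $(h,c)$ is necessary in Theorem \ref{thm:top}. The Goryachev--Chaplygin top, with $I_1=I_2=4I_3$ and $r_3=0$, has a fourth integral on the levels with $c=0$. We do not determine all exceptional levels.

The theorem concerns the generic type, and it cannot be improved to strong minimality for all non-classical tops, because of the invariant surface of Hess and Appelrot. For a non-classical symmetric top, Proposition \ref{prop:symmetric} shows that a solution on a generic level is either general or lies on an invariant algebraic curve. We do not know whether such curves exist.

Finally, Corollary \ref{cor:top}(3) reduces all algebraic relations among general solutions to relations between two of them. It is natural to ask whether all of these come from symmetries of the equations \eqref{EP}.

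\appendix
\section{On minimal types}\label{app}

We work in a sufficiently saturated differentially closed field of characteristic $0$ whose field of constants contains $\CC$. For general background see \cite{Pillay}. The \emph{generic type} of $(X,v)$ is the type over $\CC$ of a tuple $a$ of generators of the differential field $(\CC(X),v)$. Two tuples are independent over a differential field $L$ if the differential fields they generate are algebraically independent over $L$.

\begin{definition}
Let $a$ be a finite tuple with $0<\td_\CC\CC\langle a\rangle<\infty$, and let $p=\tp(a/\CC)$.
\begin{itemize}
\item $p$ is \emph{minimal} if for every differential field $L\supseteq\CC$ the tuple $a$ is either algebraic over $L$ or independent from $L$ over $\CC$.
\item A minimal type is \emph{geometrically trivial}, or just \emph{trivial}, if any pairwise independent realisations of it are independent.
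\end{itemize}
\end{definition}

Both properties depend only on $\CC\langle a\rangle^{\alg}$. A trivial minimal type is orthogonal to the constants. Pairwise independent realisations of several trivial minimal types over $\CC$ are also independent.

\begin{theorem}\label{thm:facts}
Let $a$ and $p$ be as above.
\begin{enumerate}
\item If $p$ is orthogonal to the constants, then $\CC\langle a\rangle^{\alg}$ contains a tuple whose type over $\CC$ is minimal and trivial.
\item Otherwise $\CC\langle a\rangle$ contains either a constant not in $\CC$, or a differential subfield isomorphic over $\CC$ to the function field of a non-trivial connected commutative algebraic group with a translation invariant vector field.
\end{enumerate}
\end{theorem}

Both parts are known, and we indicate the sources. For (1), take a tuple $b$ in $\CC\langle a\rangle^{\alg}$ with $\td_\CC\CC\langle b\rangle$ positive and as small as possible. Its type has no proper fibrations and is orthogonal to the constants. By \cite[Proposition 2.3]{MooPil} and the Zilber trichotomy it is interalgebraic with a power of a locally modular minimal type. By the choice of $b$ it is itself minimal. A locally modular minimal type over the constants is trivial (see \cite{HruIta} and \cite[Proposition 5.8]{CFN}).

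For (2), there is a tuple $b$ in $\CC\langle a\rangle$ whose type is non-algebraic and internal to the constants. If $\CC\langle b\rangle$ has no new constants, then the binding group of this type is transitive and commutative \cite{FJM}. The description of $\CC\langle b\rangle$ then follows from Kolchin's theory of strongly normal extensions; see \cite{JaoMoo}.

\end{document}
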